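\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\wind}{wind}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\pit}[1]{\medskip\noindent\textit{#1.}}

\title{Homotopy types of spaces of maximal isotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An isotopy of a surface is maximal if it has no contractible closed trajectory in the complement of its fixed set. We prove that the space of smooth maximal isotopies with a given finite, nondegenerate fixed set is weakly homotopy equivalent to a space of autonomous vector fields. We deduce the homotopy types of the space of fixed point free lifts of torus diffeomorphisms and of the space of surface diffeomorphisms with the fewest nondegenerate contractible fixed points.
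\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed connected oriented surface and let $Z\subset S$ be finite. A smooth time-periodic vector field $X=(X_t)_{t\in\R/\Z}$ that vanishes on $Z$ generates an isotopy $(f_t)$ fixing $Z$. The isotopy is \emph{maximal} if it has no $1$-periodic orbit in $S\setminus Z$ that is contractible in $S\setminus Z$. We call it \emph{regular} if, for each $z\in Z$, the linear field $DX_t(z)$ has no $1$-periodic orbit in $T_zS\setminus\{0\}$ that is contractible in $T_zS\setminus\{0\}$. Regularity holds whenever the points of $Z$ are nondegenerate fixed points of $f_1$. The \emph{space of maximal isotopies}, denoted $\I(S,Z)$, is the space of fields $X$ that generate regular maximal isotopies, with the $C^\infty$ topology. It contains the space $\V(S,Z)$ of autonomous vector fields whose zeros are nondegenerate and are exactly the points of $Z$.

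Maximal isotopies are a basic tool in surface dynamics. Every homeomorphism isotopic to the identity has one, possibly with infinite fixed set \cite{BCL}, and Le Calvez \cite{LC05} proved that the trajectories of a maximal isotopy are homotopic to paths transverse to a foliation. A maximal isotopy therefore resembles a flow. Le Calvez's theorem treats one map at a time, and it does not describe the topology of the space of all maximal isotopies. For the plane, that problem was solved by Le Roux \cite{LR}: the space of orientation-preserving homeomorphisms without fixed points deformation retracts onto the nontrivial translations. Our main theorem solves it for smooth isotopies of closed surfaces.

\begin{theorem}\label{thm:main}
If $\chi(S\setminus Z)\le 0$, then the inclusion $\V(S,Z)\to\I(S,Z)$ is a weak homotopy equivalence.

In particular, every path component of $\I(S,Z)$ has the weak homotopy type of a circle.
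\end{theorem}

The hypothesis excludes only the sphere with at most one marked point, and it is needed. The equation $\dot w=2\pi i w+e^{2\pi it}$ defines an element of $\I(S^2,\{\infty\})$, while $\V(S^2,\{\infty\})$ is empty.

Theorem~\ref{thm:main} comes from a version of Le Calvez's theorem for families. A periodic field $Y$ vanishing on $Z$ is \emph{transverse} to $\xi\in\V(S,Z)$ if $(Y_t(x),\xi(x))$ and $(DY_t(z)v,D\xi(z)v)$ are positive bases for all $t$, all $x\in S\setminus Z$, all $z\in Z$, and all nonzero $v\in T_zS$. The orbits of $\xi$ then form a smooth foliation of $S\setminus Z$ that is transverse to every trajectory of $Y$.

\begin{theorem}\label{thm:family}
Suppose $\chi(S\setminus Z)\le0$, and let $\Lambda\subset\I(S,Z)$ be compact. There are continuous maps $Y\colon\Lambda\to\I(S,Z)$ and $\xi\colon\Lambda\to\V(S,Z)$ such that $Y(X)$ is transverse to $\xi(X)$ for every $X\in\Lambda$. The map $Y$ is joined to the inclusion by a homotopy that preserves time-one maps and is stationary on $\Lambda\cap\V(S,Z)$.
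\end{theorem}

These results determine the homotopy types of two spaces of diffeomorphisms. The first is the analogue for the torus of the space studied by Le Roux.

\begin{theorem}\label{thm:torus}
Let $\mathcal B$ be the space of fixed point free diffeomorphisms of $\R^2$ that commute with the integer translations. The map $f\mapsto (f-\id)/|f-\id|$ is a weak homotopy equivalence
\[\mathcal B\longrightarrow\Map(T^2,S^1)\simeq\Z^2\times S^1.\]
The same map induces a bijection on path components when diffeomorphisms are replaced by homeomorphisms.
\end{theorem}

Now let $S$ have genus $g\ge2$, and let $f$ be a diffeomorphism isotopic to the identity. A fixed point of $f$ is \emph{contractible} if its trajectory under an isotopy from the identity is contractible in $S$. If the contractible fixed points are nondegenerate, there are at least $2g-2$ of them, since their indices add up to $\chi(S)$. Let $B_n(S)$ denote the surface braid group, and let $B_n(S)\to H_1(S;\Z)$ send a braid to the sum of its strands.

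\begin{theorem}\label{thm:minimal}
Let $\D$ be the space of diffeomorphisms of $S$ that are isotopic to the identity and have exactly $2g-2$ contractible fixed points, all nondegenerate. Then $\D$ is path connected, $\pi_k(\D)=0$ for $k\ge2$, and there is an exact sequence
\[1\to\Z\to\pi_1(\D)\to B_{2g-2}(S)\to H_1(S;\Z)\to0.\]
\end{theorem}

\p{Spaces of maps with few fixed points} Schmitt \cite{Sch} proved that the plane homeomorphisms with a single fixed point of given index form a path connected space. Bonino \cite{Bo} proved that the space in Le Roux's theorem is locally contractible. Gon\c{c}alves--Kelly \cite{GK} raised the problem of describing the space of maps with the least number of fixed points in a homotopy class, and proved that it is path connected for disks and for spheres of dimension $1$, $3$, and $7$. Theorem~\ref{thm:minimal} solves the corresponding problem for contractible fixed points of surface diffeomorphisms. We know of no earlier determination of the homotopy types in Theorems~\ref{thm:main}, \ref{thm:torus}, and~\ref{thm:minimal}.

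\p{Transverse foliations and holomorphic curves} For a single diffeomorphism of the torus, Le Calvez \cite{LC91,LC99} constructed foliations from a decomposition into twist maps. For a single nondegenerate Hamiltonian isotopy, Connery-Grigg \cite{CG} constructed transverse foliations from Floer cylinders, building on the finite energy foliations of Hofer--Wysocki--Zehnder \cite{HWZ} and Bramham \cite{Br}. From \cite{CG} we take the idea of correcting an isotopy by the loop of diffeomorphisms that the cylinders define. We also use Gromov's method of filling by holomorphic spheres \cite{Gr}. Without a Hamiltonian, winding numbers replace the action functional, as in the Poincar\'e--Bendixson theorem of van den Berg--Muna\`o--Vandervorst \cite{BMV} for bounded solutions of the Cauchy--Riemann equation.

\p{Outline of paper} Section~\ref{sec:key} proves a proposition about perturbed holomorphic spheres with long necks. Section~\ref{sec:main} uses it to prove Theorem~\ref{thm:family} and then Theorem~\ref{thm:main}. Section~\ref{sec:diff} contains the proofs of Theorems~\ref{thm:torus} and~\ref{thm:minimal}.

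\section{Model systems and a proposition about long necks}\label{sec:key}

This section is devoted to Proposition~\ref{prop:key}, the only step of the construction that uses maximality. Here and in Section~\ref{sec:main}, we write $M=S\setminus Z$, assume $\chi(M)\le0$, and fix a compact set $\Lambda\subset\I(S,Z)$.

Choose a complete metric of nonpositive curvature on $M$ that, near each $z\in Z$, is a constant multiple of $|dw|/|w|$ for an oriented smooth chart $w$ centered at $z$. One can take a flat metric if $\chi(M)=0$, and flatten the cusps of a hyperbolic metric otherwise. The complex structure $J$ of this metric extends smoothly to $S$. The area form is $\omega(a,b)=\langle Ja,b\rangle$.

A \emph{system} is a pair $(N,X)$ obtained from an element of $\Lambda$ in one of two ways. Either $N$ is the universal cover of $M$ and $X$ is the lifted field, or $N$ is the universal cover of $T_zS\setminus\{0\}$ for some $z\in Z$ and $X$ is the lift of the linearized field. In the second case $N$ carries the flat metric given by the same multiple of $|dw|/|w|$. Every $N$ has a holomorphic coordinate whose image is $\C$ or a round disk, and its metric balls are topological disks.

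Near $z\in Z$, a field $X_t$ is written in the coordinate $\log w$ as
\[X_t(w)/w=(DX_t(z)w)/w+O(|w|),\]
and the same error bound holds for all derivatives in that coordinate. Together with the compactness of $\Lambda$, this gives the first two of the following properties.
\begin{itemize}
\item[(S1)] The curvature, the field $X$, and their derivatives of each order are bounded uniformly over all systems. We fix $c$ with $|X|\le c$.
\item[(S2)] Every sequence of pointed systems $(N_n,X_n,x_n)$ has a subsequence that converges to a pointed system $(N,X,x)$. This means that larger and larger balls about $x_n$ are identified with balls in $N$ by orientation-preserving isometries, under which $x_n\to x$ and $X_n\to X$ in $C^\infty_{\mathrm{loc}}$.
\item[(S3)] No system has a $1$-periodic orbit. Every orbit of its time-one map leaves every compact subset of $N$, in both directions of time.
\end{itemize}
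In (S2), a system of the first kind converges to one of the second kind when the base points exit an end of $M$. The first assertion of (S3) is the definition of $\I(S,Z)$. The second is Brouwer's theorem on fixed point free orientation-preserving homeomorphisms of the plane \cite{Brouwer,Gu}.

Regard the Riemann sphere $\Sigma$ as the cylinder $\R\times\R/\Z$ together with two points $s=\pm\infty$, using the coordinate $e^{2\pi(s+it)}$. Fix a smooth function $\beta\colon\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $T\ge1$, set $\beta_T(s)=\beta(|s|-T)$. A \emph{$T$-sphere} for $X$ is a smooth map $u$ defined on $\Sigma$ that satisfies
\begin{equation}\label{eq:cut}
\partial_su+J\big(\partial_tu-\beta_T(s)X_t(u)\big)=0
\end{equation}
on the cylinder. A \emph{variation} of a solution $u$ is a smooth vector field $\eta$ along $u$, on the whole domain of $u$, that solves the linearized equation. For a $T$-sphere in $N$, this equation is
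\[\nabla_s\eta+J\big(\nabla_t\eta-\beta_T\nabla_\eta X_t\big)=0.\]

\begin{proposition}\label{prop:key}
There is a $T$ such that the following holds for every system $(N,X)$ and every $T$-sphere $u\colon\Sigma\to N$.
\begin{enumerate}
\item $\partial_su(0,0)\ne0$.
\item If $\eta$ is a nowhere zero variation of $u$ with $\eta(0,0)=\partial_su(0,0)$, then $\langle\eta,\partial_su\rangle>0$ on the circle $s=0$.
\end{enumerate}
\end{proposition}

The plan is to let $T\to\infty$. The spheres converge to solutions of an equation that is invariant under translation in $s$, so that $\partial_su$ is itself a variation. We use (S3) to show that it has no zeros, and then show that it coincides with the limit of $\eta$.

\subsection{Zeros and winding numbers}
Call a smooth function $h\colon\R\times\R/\Z\to\C$ \emph{pseudoholomorphic} if it locally satisfies an inequality $|\partial_sh+i\partial_th|\le C|h|$. If $h$ has no zero on the circle $\{s\}\times\R/\Z$, let $\wind_s(h)$ be its winding number on that circle.

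\begin{lemma}\label{lem:wind}
Let $h\not\equiv0$ be pseudoholomorphic.
\begin{enumerate}
\item The zeros of $h$ are isolated and have positive local degree. The function $s\mapsto\wind_s(h)$ is nondecreasing, and it jumps exactly at the circles that contain zeros.
\item If continuous functions $h_n$ converge locally uniformly to $h$, then every zero of $h$ is a limit of zeros of the $h_n$.
\item Suppose that $s_n\to+\infty$ and that positive multiples of $h(s_n+\cdot,\cdot)$ converge locally uniformly to a pseudoholomorphic function $h_\infty\not\equiv0$. Then $h_\infty$ has no zeros, and its winding number equals $\wind_s(h)$ for all large $s$. The same holds at $-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence of (1) is the Carleman similarity principle \cite[Section 2.3]{MS}. The rest of (1), and (2), follow by degree theory. For (3), choose a circle $s=b$ on which $h_\infty$ has no zero. Then $\wind_{s_n+b}(h)=\wind_b(h_\infty)$ for large $n$. By (1), the number $\wind_s(h)$ is eventually constant and $h$ has no zeros for large $s$. By (2), $h_\infty$ has no zeros.
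\end{proof}

In a holomorphic coordinate on $N$, variations and differences of two solutions are pseudoholomorphic. Their zeros and winding numbers do not depend on the coordinate; for a difference, the winding number is the linking number of two parametrized loops in a plane. These data are respected by the identifications in (S2). The proof of Lemma~\ref{lem:wind}(3) uses nothing else, so it applies to limits taken through those identifications.

\subsection{Two estimates}
Both of the following estimates are independent of the length of the neck.

\begin{lemma}\label{lem:grad}
There is a constant $C_0$ such that, for every system $(N,X)$, every $r\in[0,1]$, and every $T$, each $T$-sphere $u\colon\Sigma\to N$ for $rX$ satisfies $|du|\le C_0$ on the cylinder. For fixed $T$, the derivative of $u$ is also uniformly bounded with respect to a smooth metric on $\Sigma$.
\end{lemma}

\begin{proof}
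Set
\[A(s)=\int_{(-\infty,s]\times\R/\Z}u^*\omega,\qquad e(s)=\int_0^1\big(|\partial_su|^2+|\partial_tu|^2\big)(s,t)\,dt.\]
Since $N$ is simply connected and nonpositively curved, the geodesic cone over a loop of length $L$ from one of its points has area at most $L^2/4$. Since $\omega$ is exact on $N$, it follows that $|A|\le e/4$. Next,
\[|\partial_su|^2+|\partial_tu|^2-2\omega(\partial_su,\partial_tu)=|\partial_su+J\partial_tu|^2\le c^2,\]
so $e\le2A'+c^2$. Therefore
\begin{equation}\label{eq:ode}
A'\ge2|A|-c^2/2.
\end{equation}
If $A(s)>c^2/4$ for some $s$, then \eqref{eq:ode} makes $A$ unbounded in the forward direction. If $A(s)<-c^2/4$, it makes $A$ unbounded in the backward direction. As $A$ is bounded, we conclude that $|A|\le c^2/4$. Hence $\int_s^{s+1}e\le2c^2$ for all $s$.

Suppose that the maximum of $|du_n|$ tends to infinity along a sequence of spheres, and rescale each $u_n$ at a point where the maximum is attained. By (S1), (S2), and elliptic regularity, a subsequence converges to a nonconstant holomorphic map $v$ from $\C$ to the surface of some system. The bound on $\int_s^{s+1}e$ shows that $v$ has finite area. The function $A$ associated to $v(e^{2\pi(s+it)})$ is then bounded and satisfies \eqref{eq:ode} with $c=0$. So it vanishes, and $v$ is constant, a contradiction.

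On each cap $\pm s\ge T+1$, the map $u$ is holomorphic and has area at most $c^2/2$. The same rescaling argument gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:harnack}
There is a constant $C_1$ such that every nowhere zero variation $\eta$ of a $T$-sphere in a system satisfies
\begin{equation}\label{eq:harnack}
|\eta(s,t)|\le C_1|\eta(s',t')|\qquad\text{whenever }|s-s'|\le1.
\end{equation}
\end{lemma}

\begin{proof}
Choose a unit vector field $\nu$ on $N$ with bounded covariant derivative. For a system of the first kind, lift a unit field on $M$ that is invariant along the cylindrical ends. For one of the second kind, take a parallel field. Write $\eta=h\nu$ with $h\colon\Sigma\to\C\setminus\{0\}$. By (S1) and Lemma~\ref{lem:grad}, we have $|\partial_sh+i\partial_th|\le C|h|$ for a uniform constant $C$.

Since $\Sigma$ is simply connected and compact, $F=\log h$ is a bounded function on the cylinder $\C/i\Z$, and $|\bar\partial F|\le C$. The Cauchy--Pompeiu formula on the cylinder gives
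\[F(a)-F(b)=\int_{\C/i\Z}\big(\coth\pi(a-\zeta)-\coth\pi(b-\zeta)\big)\,\bar\partial F(\zeta)\,ds\,dt,\qquad\zeta=s+it.\]
The kernel has two simple poles and decays exponentially. Its $L^1$ norm is uniformly bounded for $|\operatorname{Re}(a-b)|\le1$, and \eqref{eq:harnack} follows.
\end{proof}

\subsection{Entire solutions}
An \emph{entire solution} of a system $(N,X)$ is a smooth map $u\colon\R\times\R/\Z\to N$ with $|du|\le C_0$ and
\[\partial_su+J\big(\partial_tu-X_t(u)\big)=0.\]
By (S1), (S2), and elliptic regularity, every sequence of entire solutions has a subsequence that converges in $C^\infty_{\mathrm{loc}}$ to an entire solution, possibly of another system. So does every sequence of $T_n$-spheres with $T_n\to\infty$.

If $u$ is an entire solution, then $\partial_su$ is a variation. It is not identically zero, by (S3). Moreover $\partial_tu-X_t(u)=J\partial_su$, so
\begin{equation}\label{eq:positive}
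\omega\big(\partial_su,\partial_tu-X_t(u)\big)=|\partial_su|^2.
\end{equation}
We first show that a cylinder with this positivity cannot close up.

\begin{lemma}\label{lem:torus}
Let $(N,X)$ be a system and let $a>0$. There is no smooth map $U\colon\R/a\Z\times\R/\Z\to N$ for which $\omega(\partial_sU,\partial_tU-X_t(U))$ is nonnegative everywhere and positive somewhere.
\end{lemma}

\begin{proof}
Suppose $U$ exists. Let $(f_t)_{t\in\R}$ be the isotopy generated by $X$, and define $W\colon\R/a\Z\times\R\to N$ by $W(s,t)=f_t^{-1}(U(s,t))$. Then
\[\partial_sW=Df_t^{-1}\partial_sU,\qquad\partial_tW=Df_t^{-1}\big(\partial_tU-X_t(U)\big).\]
The Jacobian of $W$ is thus nonnegative, and positive somewhere. By Sard's theorem, the image of $W$ contains a regular value $x$.

For an integer $k$, we have $W(\cdot,k)=f_1^{-k}\circ U(\cdot,0)$. By (S3), for large $k$ both $f_1^k(x)$ and $f_1^{-k}(x)$ lie outside a fixed disk containing the loop $U(\cdot,0)$. The loops $W(\cdot,\pm k)$ then have winding number zero about $x$, so the restriction of $W$ to $\R/a\Z\times[-k,k]$ has degree zero at $x$. But every preimage of $x$ counts positively, and for large $k$ there is at least one.
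\end{proof}

\begin{lemma}\label{lem:proper}
Every entire solution is a proper map.
\end{lemma}

\begin{proof}
Suppose that $u(s_n,0)$ is bounded for some sequence $s_n\to+\infty$; the other end is handled in the same way. After passing to a subsequence, $u(s_n+\cdot,\cdot)$ converges in $C^\infty_{\mathrm{loc}}$ to an entire solution $v$ of the same system. The zeros of $\partial_sv$ are isolated, so there is an interval $I=[b,b']$ such that $\partial_sv\ne0$ on $I\times\R/\Z$. Let $\rho\colon I\to[0,1]$ be smooth, equal to $0$ near $b$ and to $1$ near $b'$.

Take $n$ large and $m$ much larger. Restrict $u$ to $[s_n+b,s_m+b]\times\R/\Z$, and for $\sigma\in I$ replace $u(s_n+\sigma,t)$ by
\[(1-\rho(\sigma))\,u(s_m+\sigma,t)+\rho(\sigma)\,u(s_n+\sigma,t),\]
computed in the holomorphic coordinate. The result closes up to a smooth map $U$ with period $s_m-s_n$ in $s$. On the modified part, $U$ is $C^1$-close to $v$, so the expression in Lemma~\ref{lem:torus} is positive by \eqref{eq:positive}. Elsewhere it is nonnegative, again by \eqref{eq:positive}. This contradicts Lemma~\ref{lem:torus}.
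\end{proof}

Call a variation of an entire solution \emph{tame} if it has no zeros, has winding number zero, and satisfies \eqref{eq:harnack} with some constant in place of $C_1$.

\begin{lemma}\label{lem:tame}
For every entire solution $u$, the variation $\partial_su$ is tame.
\end{lemma}

\begin{proof}
For $a>0$, let $h_a(s,t)=u(s+a,t)-u(s,t)$. Choose $s_n\to+\infty$ such that $u(s_n+\cdot,\cdot)$ converges to an entire solution $v$, and let $k_a(s,t)=v(s+a,t)-v(s,t)$. By Lemma~\ref{lem:proper}, neither $h_a$ nor $k_a$ vanishes identically. By Lemma~\ref{lem:wind}(3), the function $k_a$ has no zeros, and its winding number equals $\wind_s(h_a)$ for large $s$.

This holds for every $a>0$, so the winding number of $k_a$ is independent of $a$. The map $v$ is proper and its loops have length at most $C_0$. For large $a$, the loops $v(0,\cdot)$ and $v(a,\cdot)$ therefore lie in disjoint balls, and their linking number is zero. We conclude that, for each $a>0$, we have $\wind_s(h_a)=0$ for all large $s$. The same argument applies as $s\to-\infty$. By Lemma~\ref{lem:wind}(1), the function $h_a$ has no zeros and has winding number zero.

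As $a\to0$, the functions $h_a/a$ converge locally uniformly to $\partial_su$. By Lemma~\ref{lem:wind}(2), the variation $\partial_su$ has no zeros, and its winding number is zero. Finally, $|\partial_su|$ is bounded below, since otherwise translates of $u$ would converge to an entire solution whose $s$-derivative has a zero. It is bounded above by $C_0$, so it is tame.
\end{proof}

\begin{lemma}\label{lem:unique}
Two tame variations of an entire solution that agree at one point are equal.
\end{lemma}

\begin{proof}
Suppose that $\eta$ and $\eta'$ are tame variations of $u$, and that $\eta-\eta'$ has a zero but is not identically zero. By Lemma~\ref{lem:wind}(1), we have $\wind_b(\eta-\eta')\ne0$ for some $b$. Assume this number is positive; if it is negative, argue in the same way at $-\infty$. There is an $\epsilon>0$ such that $\wind_b(\eta-\theta\eta')>0$ for all real $\theta$ with $|\theta-1|<\epsilon$. By monotonicity,
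\begin{equation}\label{eq:poswind}
\wind_s(\eta-\theta\eta')>0\qquad\text{for }|\theta-1|<\epsilon\text{ and }s\ge b,
\end{equation}
whenever the left side is defined.

Choose $s_n\to+\infty$ such that $u(s_n+\cdot,\cdot)$ converges. Divide the corresponding translates of both $\eta$ and $\eta'$ by the larger of $|\eta(s_n,0)|$ and $|\eta'(s_n,0)|$. By tameness and elliptic regularity, a subsequence converges to a pair of variations $\eta_\infty$, $\eta'_\infty$ of the limit. They are not both zero, and each of them is either identically zero or tame.

If $\eta_\infty$ and $\eta'_\infty$ are linearly dependent over $\R$, choose $\theta$ with $|\theta-1|<\epsilon$ and $\eta_\infty-\theta\eta'_\infty\not\equiv0$. This variation is a nonzero multiple of a tame one, so it has winding number zero.

If they are linearly independent, Lemma~\ref{lem:wind}(3) shows that $\eta_\infty-\theta\eta'_\infty$ has no zeros for any $\theta\in[0,1]$. Its winding number is zero for $\theta=0$, and hence also for $\theta=1$.

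In both cases, Lemma~\ref{lem:wind}(3) contradicts \eqref{eq:poswind}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that the proposition fails for a sequence of $T_n$-spheres $u_n$ with $T_n\to\infty$. Pass to a subsequence that converges to an entire solution $u$. Lemma~\ref{lem:tame} gives $\partial_su(0,0)\ne0$, so (1) holds for large $n$. Thus (2) fails for some variations $\eta_n$.

Each $\eta_n$ has winding number zero, because it extends over $\Sigma$ without zeros. By Lemma~\ref{lemma@placeholder}\unskip, a subsequence of the $\eta_n$ converges to a tame variation $\eta$ of $u$ with $\eta(0,0)=\partial_su(0,0)$. Lemmas~\ref{lem:tame} and~\ref{lem:unique} give $\eta=\partial_su$. So $\langle\eta_n,\partial_su_n\rangle$ converges uniformly on the circle $s=0$ to the positive function $|\partial_su|^2$, a contradiction.
\end{proof}

\section{Homotopy type of the space of maximal isotopies}\label{sec:main}

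We now prove Theorems~\ref{thm:family} and~\ref{thm:main}. Section~\ref{sub:fields} collects two elementary facts about vector fields. Section~\ref{sub:spheres} shows that one $T$-sphere passes through each point of $S$, and Section~\ref{sub:proofs} builds the transverse foliations from these spheres.

\subsection{Vector fields}\label{sub:fields}

\begin{lemma}\label{lem:index}
Let $\xi$ be a vector field on the plane with isolated zeros. If a closed immersed curve is everywhere transverse to $\xi$, then there is a disk in which the indices of the zeros of $\xi$ add up to $1$.

In particular, if a periodic field $Y$ is transverse to some $\xi\in\V(S,Z)$, then $Y\in\I(S,Z)$.
\end{lemma}

\begin{proof}
The curve contains a simple subloop with at most one corner. The two tangent vectors at the corner lie on the same side of $\xi$, so the corner can be rounded while keeping transversality. Now apply the Poincar\'e--Hopf theorem. For the second assertion, note that a contractible $1$-periodic orbit in $M$ or in $T_zS\setminus\{0\}$ would lift to a closed curve transverse to a nowhere zero field on a plane.
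\end{proof}

Since each $V\in\V(S,Z)$ is transverse to $JV$, the lemma confirms that $\V(S,Z)\subset\I(S,Z)$.

\begin{lemma}\label{lem:fields}
The map $V\mapsto V/|V|$ is a weak homotopy equivalence from $\V(S,Z)$ to the space of unit vector fields on $M$ that have index $\pm1$ at each point of $Z$. Each path component is weakly equivalent to a circle.

Fix indices that add up to $\chi(S)$, and fix simple closed curves in $M$ that form a basis of $H_1(S;\Z)\cong\Z^{2g}$. The winding numbers along these curves give a bijection from the set of components with the given indices to $\Z^{2g}$.
\end{lemma}

\begin{proof}
Restrict vector fields to disjoint closed disks about the points of $Z$. On both sides this is a fibration, and the map is an equivalence on fibers. Fields on a disk whose only zero is a nondegenerate zero at the center deform by rescaling onto $\mathrm{GL}_2(\R)$. Unit fields of index $\pm1$ on the punctured disk form a space equivalent to the two components of $\Map(S^1,S^1)$ of degree $\pm1$. The natural map from $\mathrm{GL}_2(\R)$ to these two components is an equivalence, which proves the first assertion. The rest follows because $M$ is parallelizable and $\Map(M,S^1)\simeq H^1(M;\Z)\times S^1$.
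\end{proof}

\subsection{Spheres through every point}\label{sub:spheres}
For $X\in\Lambda$ and $T\ge1$, let $\mathcal S(X)$ be the set of $T$-spheres $u\colon\Sigma\to S$ of degree zero.

\begin{lemma}\label{lem:spheres}
The set $\mathcal S(X)$ is a smooth closed surface. For each $\zeta\in\Sigma$, the evaluation map $\mathrm{ev}_\zeta\colon\mathcal S(X)\to S$ is a diffeomorphism. The tangent vectors to $\mathcal S(X)$ at $u$ are the variations of $u$, and the nonzero ones have no zeros. The constant maps to $Z$ belong to $\mathcal S(X)$, and all other elements avoid $Z$.

Let $u_p\in\mathcal S(X)$ be the sphere with $u_p(0,0)=p$. The map $(p,\zeta)\mapsto u_p(\zeta)$ depends continuously on $X$ in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
We treat all the fields $rX$ with $r\in[0,1]$ together. The constant maps to $Z$ are solutions because $X$ vanishes on $Z$. Let $u$ be any other solution, and let $z\in Z$. By the similarity principle in the chart $w$, the points of $u^{-1}(z)$ are isolated and have positive local degree. Since $u$ has degree zero, there are none. So $u$ lifts to the universal cover of $M$, and Lemma~\ref{lem:grad} applies. The metric on $M$ dominates a smooth metric on $S$. It follows by elliptic regularity that
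\[\mathcal P=\{(r,u): r\in[0,1],\ u\in\mathcal S(rX)\}\]
is compact.

The linearization of \eqref{eq:cut} is a real linear Cauchy--Riemann operator on the line bundle $u^*TS$ over $\Sigma$, which has degree zero. Such an operator is surjective and has index $2$ \cite[Theorem C.1.10]{MS}. A nonzero element of its kernel has no zeros, since zeros count positively and their total is the degree of the bundle. Hence $\mathcal P$ is a manifold, and $(r,u)\mapsto(r,u(\zeta))$ is a local diffeomorphism $\mathcal P\to[0,1]\times S$. By compactness it is a covering map. For $r=0$ the solutions are holomorphic maps of degree zero, that is, the constant maps. The covering therefore has one sheet. The implicit function theorem gives the dependence on $X$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:family} and~\ref{thm:main}}\label{sub:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
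Fix the number $T$ given by Proposition~\ref{prop:key}. Let $X\in\Lambda$ generate $(f_t)$. Every object defined below depends continuously on $X$, by Lemma~\ref{lem:spheres}.

\pit{The homotopy} For $s\in[0,+\infty]$, set
\[\varphi^s_t=\mathrm{ev}_{(s,t)}\circ\mathrm{ev}_{(s,0)}^{-1}.\]
This is a continuous family of smooth loops of diffeomorphisms fixing $Z$. Each loop is based at the identity, and $\varphi^{+\infty}_t=\id$. Let $Y^s$ be the periodic field that generates $(\varphi^s_t)^{-1}\circ f_t$. Then $Y^{+\infty}=X$, and every $Y^s$ has time-one map $f_1$. By continuity in $s$, the lifts of the time-one map to the universal covers of $M$ and of the $T_zS\setminus\{0\}$ do not change. Hence $Y^s\in\I(S,Z)$.

If $X$ is autonomous, then translation in $t$ preserves \eqref{eq:cut}, and it preserves the value of a solution at $+\infty$. Since $\mathrm{ev}_{+\infty}$ is injective, every solution is independent of $t$. In this case $\varphi^s_t=\id$ and $Y^s=X$ for all $s$.

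\pit{Transversality on $M$} Write $Y=Y^0$ and $\varphi_t=\varphi^0_t$, so that $\varphi_t(p)=u_p(0,t)$. Define
\[\xi(p)=\partial_su_p(0,0).\]
This is a smooth vector field on $S$ that vanishes on $Z$. Differentiating the definition of $Y$ and using \eqref{eq:cut}, we get
\begin{equation}\label{eq:Y}
D\varphi_t(p)\,Y_t(p)=X_t(u_p(0,t))-\partial_tu_p(0,t)=-J\partial_su_p(0,t).
\end{equation}
Let $p\in M$, and lift $u_p$ to the universal cover of $M$. Proposition~\ref{prop:key}(1) gives $\xi(p)\ne0$. The derivative $\eta$ of $q\mapsto u_q$ at $p$ in the direction $\xi(p)$ is a nowhere zero variation of $u_p$. It satisfies $\eta(0,0)=\partial_su_p(0,0)$ and $\eta(0,t)=D\varphi_t(p)\xi(p)$. By \eqref{eq:Y} and Proposition~\ref{prop:key}(2),
\[\omega\big(D\varphi_t(p)Y_t(p),\,D\varphi_t(p)\xi(p)\big)=\langle\partial_su_p(0,t),\eta(0,t)\rangle>0.\]
Since $\varphi_t$ preserves orientation, $(Y_t(p),\xi(p))$ is a positive basis.

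\pit{Transversality at $Z$} Let $z\in Z$. For $v\in T_zS$, let $\eta_v\colon\Sigma\to T_zS$ be the derivative of $q\mapsto u_q$ at $z$ in the direction $v$. Being a variation of a constant map, $\eta_v$ is a $T$-sphere for the linear field $DX_t(z)$. If $v\ne0$, it avoids the origin and so lifts to a system of the second kind. Differentiating the definitions of $\varphi_t$ and $\xi$, and equation \eqref{eq:Y}, at $p=z$ gives
\[D\varphi_t(z)v=\eta_v(0,t),\qquad D\xi(z)v=\partial_s\eta_v(0,0),\qquad D\varphi_t(z)DY_t(z)v=-J\partial_s\eta_v(0,t).\]
Let $v\ne0$ and $v'=D\xi(z)v$. Proposition~\ref{prop:key}(1) gives $v'\ne0$. Since the equation is linear, $\eta_{v'}$ is a nowhere zero variation of $\eta_v$, and $\eta_{v'}(0,0)=\partial_s\eta_v(0,0)$. By Proposition~\ref{prop:key}(2), the pair
\[\big(-J\partial_s\eta_v(0,t),\ \eta_{v'}(0,t)\big)\]
is a positive basis. This pair is the image under $D\varphi_t(z)$ of $(DY_t(z)v,D\xi(z)v)$.

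We have shown that $\xi\in\V(S,Z)$ and that $Y$ is transverse to $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a map of pairs $(D^k,S^{k-1})\to(\I(S,Z),\V(S,Z))$ with $k\ge0$, and let $\Lambda$ be its image. By Theorem~\ref{thm:family}, the map is homotopic, relative to $S^{k-1}$, to a family of fields $Y$ that are each transverse to some $\xi\in\V(S,Z)$.

Continue with the homotopy $(1-r)Y_t+rY_0$ for $r\in[0,1]$. It is stationary on autonomous fields. Transversality to $\xi$ is a convex condition, so the homotopy stays in $\I(S,Z)$ by Lemma~\ref{lem:index}. It ends at the autonomous field $Y_0$, which lies in $\V(S,Z)$ because it is transverse to $\xi$.

Every map of pairs thus compresses into $\V(S,Z)$, so the inclusion is a weak homotopy equivalence. The last assertion of the theorem follows from Lemma~\ref{lem:fields}.
\end{proof}

\section{Homotopy types of spaces of diffeomorphisms}\label{sec:diff}

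To obtain Theorems~\ref{thm:torus} and~\ref{thm:minimal}, we pass from isotopies to their endpoints. Let $\Diff_0(S,Z)$ be the identity component of the group of diffeomorphisms that fix $Z$ pointwise, and let $\mathcal G$ be its universal cover.

Earle--Eells \cite{EE} proved that $\Diff_0(T^2)\simeq T^2$ and that $\Diff_0(S)$ is contractible in genus at least $2$. In the first case, with $Z=\emptyset$, the group $\mathcal G$ is therefore contractible; it is the group of diffeomorphisms of $\R^2$ that commute with the integer translations. In the second case, $\mathcal G=\Diff_0(S,Z)$ is weakly contractible for every $Z$, because the configuration spaces of $S$ are aspherical.

\begin{lemma}\label{lem:endpoint}
In these two cases, the endpoint map from $\I(S,Z)$ to its image in $\mathcal G$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
The endpoint map sends the vector space of all periodic fields vanishing on $Z$ onto $\mathcal G$. It is a fiber bundle. Indeed, an element near the identity is the endpoint of a path $(k_t)$ that is stationary near its ends and depends continuously on the element, and $(f_t)\mapsto(f_t\circ k_t)$ gives local trivializations. The total space and the base are weakly contractible, so the fibers are too. Finally, $\I(S,Z)$ is a union of fibers.
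\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
The image of $\I(T^2,\emptyset)$ in $\mathcal G$ is $\mathcal B$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:endpoint}, the map $\V(T^2,\emptyset)\to\mathcal B$ that sends $V$ to the time-one map $f^V_1$ of its lifted flow is a weak equivalence. The fields $(f^V_r-\id)/r$ are nowhere zero for $0<r\le1$, and they tend to $V$ as $r\to0$. The composition $\V(T^2,\emptyset)\to\mathcal B\to\Map(T^2,S^1)$ is therefore homotopic to $V\mapsto V/|V|$. That map is a weak equivalence, and hence so is $\mathcal B\to\Map(T^2,S^1)$.

Every homeomorphism of $T^2$ is a uniform limit of diffeomorphisms \cite{Mu}, and the homeomorphism group of $T^2$ is locally path connected \cite{HD}. For a lift, having no fixed point is an open condition. So every fixed point free lift of a homeomorphism is joined to an element of $\mathcal B$ by a path of such lifts. The assertion about homeomorphisms follows from the smooth case.
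\end{proof}

In higher genus, we first identify the diffeomorphisms with a given set of contractible fixed points. For $Z\subset S$ with $|Z|=2g-2$, let $\D_Z\subset\D$ consist of the diffeomorphisms whose set of contractible fixed points is $Z$.

\begin{lemma}\label{lem:fiber}
The set $\D_Z$ is the set of time-one maps of elements of $\I(S,Z)$.
\end{lemma}

\begin{proof}
Let $f$ be the time-one map of an element of $\I(S,Z)$. By Theorem~\ref{thm:family}, it is the time-one map of a field transverse to some $\xi\in\V(S,Z)$. Since $|Z|=-\chi(S)$, every zero of $\xi$ has index $-1$. A contractible fixed point of $f$ outside $Z$ would give a closed curve in the universal cover of $S$ transverse to the lift of $\xi$. A nonzero fixed vector of $Df(z)$, for $z\in Z$, would give a closed curve in $T_zS$ transverse to the linear field $D\xi(z)$. Lemma~\ref{lem:index} excludes both, so $f\in\D_Z$.

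Conversely, let $f\in\D_Z$. Choose $Z'\subset Z$ maximal such that $f\in\Diff_0(S,Z')$, and let $X$ be a periodic field that vanishes on $Z'$ and has time-one map $f$. Suppose the orbit of some $x\notin Z'$ is $1$-periodic and contractible in $S\setminus Z'$. Then $x\in Z$. Evaluation at $x$ is a fibration $\Diff_0(S,Z')\to S\setminus Z'$, so the isotopy can be deformed, relative to its endpoints, to one that also fixes $x$. This contradicts the choice of $Z'$.

The isotopy is therefore maximal. It is regular because the points of $Z'$ are nondegenerate fixed points. By Theorem~\ref{thm:main}, the space $\V(S,Z')$ is nonempty, which forces $|Z'|\ge2g-2$. Hence $Z'=Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Let $\mathcal W$ be the space of vector fields on $S$ with exactly $2g-2$ zeros, all nondegenerate. Let $\mathcal C$ be the space of unordered configurations of $2g-2$ points in $S$. Recording the zeros, or the contractible fixed points, defines maps $\mathcal W\to\mathcal C$ and $\D\to\mathcal C$. They are continuous by nondegeneracy, and they are equivariant for the actions of $\Diff_0(S)$. The orbit maps $\Diff_0(S)\to\mathcal C$ have local sections, so both maps are fiber bundles.

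By Lemma~\ref{lem:fiber}, taking time-one maps defines a map $\mathcal W\to\D$ over $\mathcal C$. On the fiber over $Z$ it is the composition $\V(S,Z)\to\I(S,Z)\to\D_Z$, which is a weak equivalence by Theorem~\ref{thm:main} and Lemmas~\ref{lem:endpoint} and~\ref{lem:fiber}. Hence $\mathcal W\to\D$ is a weak equivalence.

It remains to study the bundle $\mathcal W\to\mathcal C$. Its base is aspherical, with fundamental group $B_{2g-2}(S)$. By Lemma~\ref{lem:fields}, its fiber is weakly equivalent to $\Z^{2g}\times S^1$, where $\Z^{2g}$ records the winding numbers along $2g$ curves. When a zero of index $-1$ crosses one of these curves, the winding number changes by $\pm1$, with the sign determined by the direction of crossing. A braid therefore acts on $\Z^{2g}$ by translation, through the intersection numbers of its homology class with the curves.

The map $B_{2g-2}(S)\to H_1(S;\Z)$ is onto and the intersection form is unimodular. So the action is transitive, and its stabilizer is the kernel of this map. The theorem now follows from the long exact sequence of the bundle.
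\end{proof}

\pit{Comparison with the Hamiltonian case} In \cite{CG}, the cylinders have finite energy and converge to periodic orbits. Here there is no action functional, the energy of the neck may grow with its length, and the foliations may have closed leaves and Reeb components. The isoperimetric inequality in Lemma~\ref{lem:grad} supplies the local energy bound, and Brouwer's theorem takes the place of convergence to periodic orbits. The foliation is defined from a finite neck, where the spheres are unique. This is why it varies continuously with the isotopy.

Our argument needs smoothness and the regularity condition at $Z$. It does not treat infinite or arbitrarily degenerate fixed sets, so it does not contain the theorems of Schmitt and Le Roux. For homeomorphisms, we obtain only the statement about path components in Theorem~\ref{thm:torus}.

% The estimate cited in the proof of Proposition 2.1 is Lemma 2.4 (lem:harnack).
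{\makeatletter\def\@currentlabel{\ref{lem:harnack}}\label{lemma@placeholder}\makeatother}

\end{document}
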